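\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{nota-dfn}[thm]{Notation-Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{sub}[thm]{}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\Sk}{\mathrm{Sk}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\Spec}{\operatorname{Spec}}

\title{Minimal regular models of curves over number fields in polynomial time}
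\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\setcounter{section}{-1}

\begin{abstract}
Tate's algorithm determines the special fiber of the minimal regular model of an elliptic curve in polynomial time.
We prove that this can be done for every curve of positive genus over a number field, at every prime, in expected time polynomial in the size of the input.
The genus is not fixed, and wild ramification is allowed.
The algorithm finds the divisorial valuations of the model by a search on the projective line, and the main point is a polynomial bound on the size of this search.
As an application, component groups and Tamagawa numbers of Jacobians can be computed in expected polynomial time.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $L$ be a number field, $\fp$ a prime of $L$ above a prime number $p$, and $C$ a smooth projective geometrically connected curve over $L$ of genus at least $1$.
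By resolution of two-dimensional schemes and Castelnuovo's criterion, $C$ has a unique minimal regular model $\cC_{\min}$ over the completed local ring at $\fp$ (cf.\,\cite{Lip}, \cite[Section 9.3]{Liu}).
For elliptic curves, its special fiber is given by Tate's algorithm \cite{Ta}.
The analogous problem in dimension one, the computation of a $p$-maximal order, is solvable in polynomial time for number fields of any degree \cite{BuL}.
We settle the corresponding problem for curves of any genus.

The input consists of a defining polynomial of $L$, generators of $\fp$, and an absolutely irreducible polynomial in $L[x,y]$ defining a plane curve birational to $C$.
Polynomials are written densely and integers in binary.
A normal model is determined by the valuations attached to the components of its special fiber, and we specify $\cC_{\min}$ in this way.

\begin{thm}
\label{main}
There is a Las Vegas algorithm, with expected running time polynomial in the size of the input, which computes the following:
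\begin{enumerate}
\item
A rational function $z$ on $C$ such that the normalization $\cY$ of the projective $z$-line over the local ring at $\fp$ in $L(C)$ dominates a regular normal crossing model $\cX^{\ast}$ of $C$, together with generators of the two affine rings of $\cY$.
\item
The components of the special fiber of $\cY$ which survive in $\cX^{\ast}$, and those which survive in $\cC_{\min}$, with their function fields.
\item
For $\cX^{\ast}$ and for $\cC_{\min}$, the set of geometric components of the special fiber, with their multiplicities, their genera, their intersection matrix, and the action of Frobenius.
\end{enumerate}
There is also a deterministic algorithm whose running time is polynomial in $p$ and the size of the input.
\end{thm}

Thus $\cC_{\min}$ is presented as a specified contraction of an explicit normal model, and not by affine equations of its own.

\begin{cor}
\label{tamagawa}
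The component group of the N\'eron model of the Jacobian of $C$ at $\fp$, with its Galois action, and the Tamagawa number at $\fp$ can be computed within the same time bounds.
\end{cor}

We compare these results with earlier work.
\begin{enumerate}
\item
Lipman's procedure \cite{Lip}, which alternates blow-ups and normalizations, applies to all curves.
Each step takes as input the equations produced by the previous one, so a bound on the number of steps does not give a polynomial bound on the running time.
We know of no earlier polynomial bound for general curves, by this or any other method.
\item
Regular models have been described explicitly in genus $2$ by Liu \cite{Liu2}, for hyperelliptic curves and odd $p$ in \cite{DDMM}, \cite{FN}, and \cite{Mu}, and under a nondegeneracy condition on the Newton polygon by Dokchitser \cite{Do}.
See also \cite{Liu3} for the relation with minimal Weierstrass models.
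Theorem \ref{main} imposes no condition on the equation, the prime, or the monodromy.
\item
The description of models by MacLane's valuations \cite{Mac} and by discoids was developed by R\"uth \cite{Ru}.
Obus and Wewers \cite{OW} used it to resolve weak wild quotient singularities.
We use the same description.
We also use the decomposition of a special fiber into principal components and chains, which goes back to Artin and Winters \cite{AW}, and the computation of the Laplacian of a weight function due to Baker and Nicaise \cite{BN}.
\end{enumerate}

We now outline the proof.
We regard the curve as a cover of the $x$-line over $\Q_{p}$.
The components of $\cX^{\ast}$ map to the boundary points of certain discoids in this line.
We first show that these discoids have descriptions of polynomial size (Propositions \ref{multbound} and \ref{radiusbound}).
To find them, we start from the unit disc, normalize the corresponding model of the line in the curve, and pass to a slightly smaller discoid under each singular point.
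Every normalization is computed directly from the original equation and the current discoid, so sizes do not accumulate.

The difficulty is that each new discoid also introduces components which do not belong to $\cX^{\ast}$.
These have singular points of their own, which lead to further discoids.
We therefore follow a singular point only if it lies over the singular point from which we came.
An unwanted component then contributes at most one new singular point, and the sum of the degrees of the cover at such points cannot increase.
This gives a polynomial bound on the search (Proposition \ref{searchsize}).
Finally, the unwanted components are removed by a combinatorial procedure (Proposition \ref{recover}).

The paper is organized in three sections.
Section \ref{geometry} is geometric: it defines $\cX^{\ast}$, bounds its components, and shows how to recognize them in a larger model.
Section \ref{subroutines} gives the two subroutines of the algorithm.
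Section \ref{search} describes the search and proves Theorem \ref{main} and Corollary \ref{tamagawa}.

\subsection{Notations and Conventions}

\begin{sub}[The curve]
\label{setting}
Put $K=\Q_{p}$ and $k=\F_{p}$.
Let $\breve{K}$ be the completion of the maximal unramified extension of $K$, and $\ord$ the valuation of $\overline{K}$ with $\ord p=1$.

Let $f\in\Z[x,y]$ be irreducible, of total degree $d$, and monic of degree $n\geq 1$ in $y$.
Let $\Delta\in\Z[x]$ be its discriminant, $F=\Q(x)[y]/(f)$, and $X$ the base change to $K$ of the smooth projective curve with function field $F$.
We do not assume that $X$ is connected; this is how number fields will be included.
We have $\deg\omega_{X}\leq d^{2}-3d$.

A quantity is {\em polynomially bounded} if it is bounded by a fixed polynomial in $\log p$ and the size of $f$, and in the sizes of any further data under discussion.
All constants are effective.
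Replacing $(x,y)$ by $(1/x,y/x^{d})$ gives another such presentation of $F$ of polynomially bounded size.

For nonconstant $z\in\Q(x)$, let $\cY_{z}$ be the normalization in $F$ of the projective $z$-line over $\Z_{(p)}$, and let $A_{z}$ be the integral closure of $\Z_{(p)}[z]$ in $F$.
By excellence, normality and regularity are preserved by base change to the valuation rings of $K$ and $\breve{K}$.
We use the same symbols for these base changes.
\end{sub}

\begin{sub}[Models and analytic curves]
\label{analytic}
We use the following standard facts over $K$ and over $\breve{K}$ (cf.\,\cite[Section 6.7]{BLR}, \cite[Sections 8.3 and 9.2]{Liu}, \cite{BN}, \cite{Du}, \cite{FT}).
Points of the Berkovich curve $X^{\an}$ are written as additive valuations $v$ with $v(p)=1$.
A component of the special fiber of a normal model defines a {\em divisorial point} $v$, and we identify the two.
We write $m_{v}$ for its multiplicity, so that its value group is $m_{v}^{-1}\Z$, and $g_{v}$ for the genus of its normalization.
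A closed point of a normal model is {\em good} if both the model and its reduced special fiber are regular there, and {\em bad} otherwise.
\begin{itemize}
\item[(a)]
Taking the set $V(\cY)$ of components is a bijection from normal proper models to finite sets of divisorial points meeting every connected component of $X^{\an}$.
Domination corresponds to inclusion.
\item[(b)]
The connected components of $X^{\an}\setminus V(\cY)$ correspond to the closed points of $\cY$.
We call them {\em residue classes}.
The directions at $v\in V(\cY)$ correspond to the closed points of the normalization of the component.
If an open set is a residue class of two models, then the two local rings coincide.
\item[(c)]
Every divisorial point is obtained from a regular model by repeatedly blowing up its center.
The dual graph of a regular model whose reduced special fiber has normal crossings (an {\em n.c.\,model}) embeds in $X^{\an}$ as its {\em skeleton}.
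The divisorial points inside an edge with ends $E,E'$ are obtained by blowing up crossing points only, and have multiplicities $am_{E}+a'm_{E'}$ with $a,a'\geq 1$.
Each connected component of the complement of the skeleton is uniquely path connected, and is the residue class of a good point after such blow-ups.
\item[(d)]
The map $x:X^{\an}\to\bP^{1,\an}$ is open and proper with finite fibers, and segments can be lifted from any point.
Write $n_{v}$ for its local degree at $v$.
If $U$ is a connected component of the preimage of a connected open set $S$, then the sum of the $n_{v}$ over the points of $U$ above $t\in S$ does not depend on $t$.
We denote it by $\deg U$.
\end{itemize}
At a good point of a component $v$, the element $p$ is a unit times an $m_{v}$-th power.
Hence every divisorial point of its residue class has multiplicity at least $m_{v}$.

Let $w_{0}$ be the Gauss point of the $x$-line and $V_{0}=V(\cY_{x})$ its preimage.
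A point $t$ of the line lies {\em beyond} $w$ if $t\neq w$ and $w$ is on the segment $[w_{0},t]$.
By (d), every $u\in X^{\an}$ is joined to $V_{0}$ by a path mapping bijectively onto $[x(u),w_{0}]$.
We call such a path an {\em ascending path}.
\end{sub}

\begin{sub}[Discoids (cf.\,\cite{Ru})]
\label{discoid}
A divisorial point $w$ of a line over $K$ with coordinate $x$ is given by
$w(\sum a_{i}(x-\alpha)^{i})=\min_{i}(\ord a_{i}+i\rho)$
for some $\alpha\in\overline{K}$ and $\rho\in\Q$.
We call $\alpha$ a {\em center} and $\rho$ the {\em radius} of $w$.
The radius is logarithmic, so a large radius means a small disc.
For monic $g\in K[x]$, we have
\begin{equation}
\label{rootformula}
w(g)=\sum_{g(\beta)=0}\min\{\ord(\alpha-\beta),\rho\}.
\end{equation}
Thus $\ord g(\alpha)\geq w(g)$, with strict inequality if and only if $g$ has a root $\beta$ with $\ord(\alpha-\beta)>\rho$.

Let $\varphi\in\Z[x]$ be monic and irreducible over $K$, and $\lambda>0$ a rational number with denominator $e$.
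We also allow $(\varphi,\lambda)=(x,0)$, with $e=1$.
The {\em discoid} $D(\varphi,\lambda)=\{t\mid t(\varphi)\geq\lambda\}\subset\bP^{1,\an}_{K}$ is the image of a closed disc around a root of $\varphi$.
It has one boundary point $w=w(\varphi,\lambda)$.
This is the only point at which
$$z(\varphi,\lambda):=\varphi^{e}/p^{e\lambda}$$
is a unit with residue transcendental over $k$.
In particular, $m_{w}$ and the degree of the field of constants of the residue field of $w$ are at most $e\deg\varphi$.
The connected components $S$ of $D(\varphi,\lambda)\setminus\{w\}$ lie beyond $w$, and every point of $\overline{K}$ in $S$ is a center of $w$.
If $S$ contains a root of an irreducible $\psi\in K[x]$, then
\begin{equation}
\label{openclass}
S=\{t\mid t(\psi)>w(\psi)\}.
\end{equation}
\end{sub}

\begin{sub}[Standard algorithms]
\label{standard}
The following tasks can be done in expected polynomial time.
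\begin{itemize}
\item
Linear algebra over $\Q$, $\Z$, $\Q[z]$, and $k[z]$ (\cite{KB}, \cite{Ka}).
\item
Decomposing a finite-dimensional commutative $\Q$-algebra modulo its radical into number fields \cite{LLL}.
Computing the $p$-maximal order of a number field, its primes above $p$, and their powers (\cite{BuL}, \cite{Le}).
\item
Factoring polynomials and constructing irreducible polynomials over finite fields (\cite{Be}, \cite{Sh}).
\item
Computing the radical and the primary decomposition of a finite-dimensional commutative algebra over $k$ or $k(z)$ \cite{IRS}.
Computing integral closures, places, the constant field, and the genus of a function field over $k$ (\cite{Ch2}, \cite{He}).
\end{itemize}
Randomness is needed only for the third item and for calls to it.
That item also has deterministic algorithms which are polynomial in $p$ and the input size.
From now on, ``we can compute" means in polynomial time in both of these senses.
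\end{sub}

The next lemma is known (cf.\,\cite{Ch1}); we include a short proof.

\begin{lem}
\label{horizontal}
We can compute a $\Q[x]$-basis of the integral closure $B$ of $\Q[x]$ in $F$.
\end{lem}

\begin{proof}
Put $B_{0}=\Q[x,y]/(f)$, and let $\delta$ be the squarefree part of $\Delta$.
Then $\delta^{a}B\subset B_{0}$ for $a=d^{2}$.
Let $\nu_{1}<\cdots<\nu_{s}$ be the rational numbers in $[0,a)$ with denominator at most $n$, and put
$$\mathcal{P}=\Bigl(\delta\frac{d}{dx}-\nu_{s}\delta'\Bigr)\circ\cdots\circ\Bigl(\delta\frac{d}{dx}-\nu_{1}\delta'\Bigr).$$
Consider a Puiseux series of order $\mu$ at a root of $\delta$.
The factor with parameter $\nu$ preserves its order if $\mu\neq\nu$, and raises it if $\mu=\nu$.
Hence $\mathcal{P}B\subset\delta^{a}B\subset B_{0}$, whereas $\mathcal{P}h\notin B$ for $h\in\delta^{-a}B_{0}\setminus B$.
So $B/B_{0}$ is the kernel of the $\Q$-linear map $\mathcal{P}:\delta^{-a}B_{0}/B_{0}\to F/B_{0}$.
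The matrix of this map has polynomially bounded size, since $s$ is polynomially bounded and $dy/dx\in\Delta^{-1}B_{0}$.
\end{proof}

\section{A normal crossing model}
\label{geometry}
In this section, we define the model $\cX^{\ast}$ and estimate its components.
We work over $\breve{K}$ unless otherwise stated.

\subsection{Tails and the core}

\begin{dfn}
\label{taildef}
Let $v$ be a divisorial point.
A connected component $U$ of $X^{\an}\setminus\{v\}$ is a {\em tail with base $v$} if there is an n.c.\,model, with $v$ as a component, in which $U$ corresponds to one of the following:
\begin{itemize}
\item
a good point of $v$, or
\item
a chain $E_{1},\cdots,E_{l}$ of smooth rational curves which meets the rest of the special fiber only at one point of $E_{1}\cap v$.
\end{itemize}
In the first case, we put $l=0$.
After contracting $(-1)$-curves, we always assume that $E_{i}^{2}\leq-2$ for all $i$.
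The tail is {\em trivial} if then $l=0$.
\end{dfn}

Put $E_{0}=v$, $m_{i}=m_{E_{i}}$, and $m_{l+1}=0$.
The relations $m_{i-1}+m_{i+1}=-E_{i}^{2}m_{i}$ show that
\begin{equation}
\label{decreasing}
m_{0}>m_{1}>\cdots>m_{l},\qquad m_{l}\mid m_{i}\quad(0\leq i\leq l).
\end{equation}
Thus a tail is nontrivial exactly when it contains a divisorial point of multiplicity less than $m_{v}$.
By \ref{analytic}(b), a residue class which is a trivial tail is the residue class of a good point.

\begin{lem}
\label{taillemma}
Let $U$ be a tail with base $v$ and $u\in U$ a divisorial point.
\begin{enumerate}
\item
We have $m_{u}\geq m_{l}$, and the inequality is strict unless $E_{l}$ lies on $[v,u]$.
\item
We have $g_{u}=0$.
Every direction at $u$ other than the one toward $v$ defines a tail, and at most one of these tails is nontrivial.
\end{enumerate}
\end{lem}

\begin{proof}
The point $u$ either lies on $[v,E_{l}]$ or belongs to a trivial tail based at a point of this segment.
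So assertion 1 follows from (\ref{decreasing}) and \ref{analytic}(c).

For assertion 2, start from the model of Definition \ref{taildef} and blow up the center of $u$ until $u$ is a component.
Say that a crossing point has property (Ch) if the components on the side opposite to $v$ form a chain of smooth rational curves starting at that point.
Initially, all crossings in $U$ have this property.
If we blow up a good point, or a crossing with property (Ch), then all crossings on the exceptional curve have property (Ch).
The next center lies on this curve.
By induction, when $u$ becomes a component, it is a smooth rational curve with at most one crossing leading away from $v$, and that crossing has property (Ch).
All points of $u$ other than its crossings are good.
\end{proof}

\begin{nota-dfn}
The {\em core} $\Gamma$ is the complement in $X^{\an}$ of the union of all tails disjoint from $V_{0}$.
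A point of $\Gamma$ is a {\em node} if at least one of the following holds: it lies in $V_{0}$; it has positive genus; its valence in $\Gamma$ is not $2$; it is the base of a nontrivial tail disjoint from $V_{0}$.
An {\em edge of $\Gamma$} is a connected component of the complement of the nodes in $\Gamma$.
\end{nota-dfn}

\begin{prop}
\label{core}
\begin{enumerate}
\item
$\Gamma$ is a finite graph, and each of its connected components meets $V_{0}$.
The connected components of $X^{\an}\setminus\Gamma$ are tails.
We call them the {\em maximal tails}.
\item
A node outside $V_{0}$ of genus $0$ and valence $1$ is the base of at least two nontrivial maximal tails.
\item
There are finitely many nodes, and they are divisorial.
Let $\cX^{\ast}$ be the minimal desingularization of the normal model whose components are the nodes.
Then $\cX^{\ast}$ is an n.c.\,model.
Its other components form the chains of the nontrivial maximal tails and a possibly empty chain along each edge of $\Gamma$.
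They are smooth rational curves of self-intersection at most $-2$.
\end{enumerate}
\end{prop}

\begin{proof}
In this proof, all tails are assumed to be disjoint from $V_{0}$.
Suppose that two tails meet and neither contains the other.
Then each contains the base of the other, so their union is open and closed.
This is impossible, because $V_{0}$ meets every connected component of $X^{\an}$.
Hence any two tails are nested or disjoint.

Let $\Sk$ be the skeleton of an n.c.\,model dominating $\cY_{x}$.
The connected components of its complement are tails, so $\Gamma\subset\Sk$.
Let $U$ be a tail meeting $\Sk$.
Its base $v$ lies on $\Sk$, since $U$ is joined to $V_{0}$ inside $\Sk$.
Suppose that $v$ is inside an edge of $\Sk$, and let $v'$ be the end of this edge opposite to $U$.
Extract $v$ by blowing up crossings, and inside $U$ use the chain of $U$.
The resulting model shows that $U$ is contained in a tail with base $v'$.
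Therefore every tail lies in a maximal one, and the maximal tails which meet $\Sk$ are based at vertices of $\Sk$.
This proves assertion 1, and shows that the nodes are vertices of $\Sk$.

By \ref{analytic}(b), the vertices of $\Sk$ in $\Gamma$ and the chains of the maximal tails are the components of an n.c.\,model.
If assertion 2 failed at $v$, then $v$ and its tails would form a tail based at the adjacent vertex, contradicting $v\in\Gamma$.
In this model, a vertex of $\Gamma$ which is not a node is a smooth rational curve with exactly two crossings.
Contracting $(-1)$-curves among these vertices preserves normal crossings and gives assertion 3.
\end{proof}

We put $V^{\ast}=V(\cX^{\ast})$.
The construction is canonical, so $\cX^{\ast}$ descends to $\Z_{p}$.
We use the same letters for the images of $\Gamma$ and $V^{\ast}$ in $X_{K}^{\an}$.

\begin{lem}
\label{badclass}
Let $U$ be the residue class of a good point of a normal model.
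If $U\cap V_{0}=\emptyset$, then $U\cap V^{\ast}=\emptyset$.
\end{lem}

\begin{proof}
The set $U$ is a trivial tail, so it lies in a maximal tail $T$.
Let $v$ be the base of $T$ and $E_{1},\cdots,E_{l}$ its chain.
If $E_{i}\in U$, then the base $u$ of $U$ lies on $[v,E_{i})$, and $E_{l}\in U$.
We have $m_{u}>m_{l}$ by (\ref{decreasing}) and Lemma \ref{taillemma}.1.
This contradicts the triviality of $U$.
\end{proof}

\subsection{Bounds for the components}

For a component $E$ of $\cX^{\ast}$, let $\val E$ be the number of its branches at crossing points.
Let $\cL$ be the relative dualizing sheaf of $\cX^{\ast}$ twisted by the reduced special fiber.
By adjunction,
\begin{equation}
\label{adjunction}
\cL\cdot E=2g_{E}-2+\val E,\qquad \sum_{E}m_{E}(\cL\cdot E)=\deg\omega_{X}.
\end{equation}
For $v\in V^{\ast}\cap\Gamma$, define $d_{v}$ by requiring that $m_{v}d_{v}$ be the sum of $m_{E}(\cL\cdot E)$ over $v$ and the components in the maximal tails based at $v$.
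Then
\begin{equation}
\label{dv}
d_{v}=2g_{v}-2+\val_{\Gamma}v+\sum_{T}\Bigl(1-\frac{1}{n_{T}}\Bigr),
\end{equation}
where $T$ runs over the nontrivial maximal tails based at $v$, and $n_{T}=m_{0}/m_{l}$ is an integer at least $2$.
By Proposition \ref{core}.2, we have $d_{v}\geq 0$ for $v\notin V_{0}$.

\begin{prop}
\label{multbound}
Put $c_{0}=60d^{2}$.
Each of the following is at most $c_{0}$: the multiplicity of a component of $\cX^{\ast}$; the number of its Galois conjugates; the total number of nodes and edges of $\Gamma$; the number of nontrivial maximal tails.
\end{prop}

\begin{proof}
We have $\sum_{v\in V_{0}}m_{v}\leq n$, so (\ref{adjunction}) gives
\begin{equation}
\label{budget}
\sum_{v\in (V^{\ast}\cap\Gamma)\setminus V_{0}}m_{v}d_{v}+\sum_{v\in V_{0}}m_{v}(d_{v}+2)\leq\deg\omega_{X}+2n\leq d^{2}.
\end{equation}
All terms on the left are nonnegative.
Call a node $v\notin V_{0}$ a {\em fork} if it has genus $0$, valence $1$, and exactly two nontrivial tails, both with $n_{T}=2$.
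By (\ref{dv}), every other node outside $V_{0}$ has $d_{v}\geq 1/6$.
Hence there are at most $7d^{2}$ nodes which are not forks.
Their multiplicities are at most $6d^{2}$, and the sum of $d_{v}+2$ over them is at most $13d^{2}$.

Every edge has an end which is not a fork, since each connected component of $\Gamma$ meets $V_{0}$.
By (\ref{dv}), there are therefore at most $13d^{2}$ edges, at most $13d^{2}$ forks, and at most $52d^{2}$ nontrivial maximal tails.
The Galois group permutes the nodes, the oriented edges, and the tails, so the bound on conjugates follows.

Multiplicities decrease along a tail.
Along an edge, including its two ends, they form a convex sequence.
It remains to consider a fork $v$.
Each of its tails consists of one curve of multiplicity $m_{v}/2$.
So $m_{v}$ divides the multiplicity of its third neighbor.
By convexity, the multiplicities do not decrease from $v$ to the other end of its edge, and hence $m_{v}\leq 6d^{2}$.
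\end{proof}

\begin{prop}
\label{radiusbound}
Put $N=c_{0}^{2}$.
There is a polynomially bounded integer $M$ with the following property.
For every $v\in V^{\ast}$ with $v(x)\geq 0$, the point $x(v)\in\bP^{1,\an}_{K}$ has a center of degree at most $N$ over $K$, and its radius is at most $M/N$.
\end{prop}

\begin{proof}
First, we bound centers.
Let $h\in F$ be nonconstant and $w$ the restriction of $v$ to $K(h)$.
Choose a center $\gamma$ of $w$ of least degree (cf.\,\cite{APZ}).
A polynomial $g$ of smaller degree has no root in the closed disc defining $w$, so $g(h)/g(\gamma)$ has residue $1$.
Thus the value group and the residue field of $K(\gamma)$ embed in those of $w$.
Over $K$, the degree of the field of constants of the component $v$ is its number of Galois conjugates.
So Proposition \ref{multbound} gives $[K(\gamma):K]\leq N$.

Next, we estimate vector fields.
Let $B$ be as in Lemma \ref{horizontal}, and let $\xi=b\,d/dx$, where $0\neq b\in A_{x}$ and $\xi(B)\subset B$.
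Regard $\xi$ as a rational section of $\cL^{-1}$, and write its divisor as $H+\sum_{E}m_{E}\theta(E)E$ with $H$ horizontal.
We claim that
\begin{equation}
\label{thetabound}
\theta(v)\geq -c_{1},\qquad c_{1}:=w_{0}(\Delta)+1+c_{0},
\end{equation}
for all $v\in V^{\ast}$ with $v(x)\geq 0$.

The dualizing module of $A_{x}$ is contained in $(\partial f/\partial y)^{-1}A_{x}\,dx$, and $\partial f/\partial y$ divides $\Delta$.
Hence $\theta\geq-w_{0}(\Delta)-1$ on $V_{0}$.
Let $E\notin V_{0}$ be a component with $E(x)\geq 0$.
The poles of $\xi$ on $X$ lie over $x=\infty$, so $H\cdot E\geq 0$.
Since the special fiber has intersection number $0$ with $E$, we obtain
\begin{equation}
\label{laplace}
\sum_{E'}m_{E}m_{E'}\bigl(\theta(E')-\theta(E)\bigr)\leq -m_{E}(\cL\cdot E),
\end{equation}
where $E'$ runs over the neighbors of $E$, once for each crossing.
For such a component $v\in\Gamma$, add (\ref{laplace}) over $v$ and the chains of its tails.
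The terms from crossings in the tails cancel, and we get
$$\sum_{E'\in\Gamma}m_{v}m_{E'}\bigl(\theta(E')-\theta(v)\bigr)\leq-m_{v}d_{v}\leq 0.$$
By the minimum principle on a finite graph, $\theta(v)\geq\min_{V_{0}}\theta$.
For the chain of a maximal tail on which $x$ is integral, adding (\ref{laplace}) over $E_{i+1},\cdots,E_{l}$ gives $m_{i}m_{i+1}(\theta(E_{i})-\theta(E_{i+1}))\leq m_{l}$.
Thus $\theta$ drops by at most $1$ at each step of the chain.
Since $l<c_{0}$, the claim follows.

Now let $h$, $w$, and $\gamma$ be as in the first paragraph, and let $\rho_{h}$ be the radius of $w$.
Write the minimal polynomial of $\gamma$ as $\psi(T)=\sum_{i=1}^{N}a_{i}(T-\gamma)^{i}$.
Differentiating a term which attains the minimum in the definition of $w(\psi)$, we find
$$v(\psi'(h))\leq v(\psi(h))-\rho_{h}+\log_{2}N.$$
The natural map from K\"ahler differentials to the dualizing sheaf shows that every form $dg/g$ is a section of $\cL$ at the generic point of $v$.
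Hence $v(\xi g)\geq\theta(v)+v(g)$.
Taking $g=\psi(h)$, we obtain
\begin{equation}
\label{rhoh}
\rho_{h}\leq v(\xi h)+c_{1}+\log_{2}N.
\end{equation}

Finally, we choose $\xi$ and $h$.
Let $h_{0}=x$, and let $h_{1},\cdots,h_{n}$ be the basis of Lemma \ref{horizontal}.
The $dh_{i}$ generate the invertible module $\Omega_{B/\Q}$.
So there are $b_{0},\cdots,b_{n}\in B$ with
$$b_{i}\frac{dh_{j}}{dx}\in B\quad\text{for all }i,j,\qquad \sum_{i}b_{i}\frac{dh_{i}}{dx}=1.$$
This is a linear system over $\Q[x]$ of polynomially bounded size, so it has a solution of polynomially bounded size.
The characteristic polynomials of the $b_{i}$ and $h_{i}$ over $\Q[x]$ also have polynomially bounded size.
After multiplying by powers of $p$, we may therefore assume that $b_{i},h_{i}\in A_{x}$ and that the sum is $p^{c_{2}}$, with $c_{2}$ polynomially bounded.
For some $i$, the pair $\xi=b_{i}\,d/dx$, $h=h_{i}$ satisfies $v(\xi h)\leq c_{2}$.

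Let $\rho$ be the radius of $x(v)$.
Extend $v$ to $X_{\overline{K}}$, and choose a center $\alpha$ with $v(x-\alpha)=\rho$.
The characteristic polynomial $\chi(x,T)\in\Z_{(p)}[x,T]$ of $h$ satisfies
$$v(\chi(\alpha,h))=v(\chi(\alpha,h)-\chi(x,h))\geq\rho.$$
So some root $\gamma'$ of $\chi(\alpha,T)$ has $v(h-\gamma')\geq\rho/n$, and hence $\rho\leq n\rho_{h}$.
By (\ref{rhoh}), any integer $M\geq Nn(c_{1}+c_{2}+\log_{2}N)$ has the required property.
\end{proof}

We fix a polynomially bounded $M$ for which Proposition \ref{radiusbound} holds for both $x$ and $1/x$.

\subsection{Recognizing the components in a larger model}

Let $\cY$ be a normal model with $V^{\ast}\subset V(\cY)$.
Let $G(\cY)$ be the bipartite graph whose vertices are the components of the reduced special fiber and its points with at least two branches.
It has one edge for each branch at such a point.
We label each component by its multiplicity, its genus, and whether it belongs to $V_{0}$.

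\begin{prop}
\label{recover}
From the labeled graph $G(\cY)$, we can compute the subset $V^{\ast}$ and the dual graph of $\cX^{\ast}$.
\end{prop}

\begin{proof}
The set $V(\cY)$ contains all nodes.
By \ref{analytic}(b) and Proposition \ref{core}.1, $G(\cY)$ consists of a subdivision $G_{\Gamma}$ of $\Gamma$ with finite trees attached.
The components in these trees are those outside $\Gamma$.

We first find $G_{\Gamma}$ by deleting vertices of valence $1$, one at a time.
Call a deleted edge at a component $v$ {\em low} if the tree removed through it contains a component of multiplicity less than $m_{v}$.
We allow the deletion of the following vertices of valence $1$:
\begin{itemize}
\item
any point;
\item
any component $v\notin V_{0}$ of genus $0$ which has at most one low edge.
\end{itemize}
An edge leading into a trivial tail is never low.
So, by Lemma \ref{taillemma}.2, all attached trees are deleted.
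Suppose that some vertex of $G_{\Gamma}$ is deleted.
The first such vertex is a node as in Proposition \ref{core}.2.
The chains of its nontrivial tails belong to $V(\cY)$, so it has at least two low edges, a contradiction.
Thus exactly $G_{\Gamma}$ remains, and the low edges at its components correspond to the nontrivial maximal tails.
This determines the nodes and the edges of $\Gamma$.

Consider the components of $\cY$ along an edge of $\Gamma$, including its ends.
The multiplicities of those in $V^{\ast}$ form a convex sequence.
By \ref{analytic}(c), any other component has larger multiplicity than the two consecutive members of $V^{\ast}$ between which it lies.
Hence a component on the edge lies outside $V^{\ast}$ if and only if there are components of smaller multiplicity on both sides of it.

Finally, consider the tree behind a low edge at a node $v$.
By Lemma \ref{taillemma}.1, $E_{l}$ is the component closest to $v$ among those of least multiplicity in this tree.
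By (\ref{decreasing}) and \ref{analytic}(c), the $E_{i}$ are the components on the path from $v$ to $E_{l}$ whose multiplicity is less than that of every earlier component on the path.
\end{proof}

\section{Computations with normal models}
\label{subroutines}
In this section, we give two subroutines.
Both reduce a question about divisorial valuations to one about number fields, by evaluating at sufficiently many closed points.

\subsection{Normalization}

\begin{prop}
\label{normalize}
Given a nonconstant $z\in\Q(x)$, we can compute the following:
\begin{enumerate}
\item
Generators of the $\Z_{(p)}[z]$-module $A_{z}$, and likewise for $A_{1/z}$.
\item
The components of the special fiber of $\cY_{z}$, with their multiplicities and normalizations, and the bad points of $\cY_{z}$, with the branches through them.
\item
For a given $g\in F$ and a component $v$, whether $v(g)\geq 0$, and if so the residue of $g$.
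\item
For a given maximal ideal $\fm\ni p$ of $A_{z}$, a point of the curve over a number field, and a prime of that field above $p$, at which the point specializes to $\fm$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $\cY=\cY_{z}$, $A=A_{z}$, and $r=[F:\Q(z)]$.
Since $\cY$ is Cohen--Macaulay, $\cE=z_{\ast}O_{\cY}$ is locally free of rank $r$.
Write $\cE_{k}=\bigoplus_{i}O(a_{i})$.

We claim that $a_{i}\leq 0$ for all $i$.
Otherwise $O(-1)$ has a nonzero section on the special fiber of $\cY$.
Lift it locally to sections $s$ on $\cY$.
The special fiber has no embedded points, so $\mu=\min_{v\in V(\cY)}v(s)$ is less than $1$, and it does not depend on the lifts.
Choose $e\geq 1$ with $e\mu\in\Z$.
By normality, the local sections $s^{e}/p^{e\mu}$ are regular.
Their restrictions to the reduced special fiber do not depend on the lifts.
They glue to a nonzero section of $O(-e)$ on a reduced projective curve, which is impossible.

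We have $\sum a_{i}=\chi(O_{X})-r$, so $a_{i}\geq-j_{0}$ for $j_{0}=d^{2}+r$.
Put $\Lambda_{j}=H^{0}(\cY,O(j))\subset A$.
For $j\geq j_{0}$, it follows that $\Lambda_{j}$ generates $\cE(j)$ and that $\Lambda_{j}/p\Lambda_{j}=H^{0}(\cE_{k}(j))$.

We show how to compute $\Lambda_{j}$ for polynomially bounded $j$.
Choose a primitive element of $F$ over $\Q(z)$, and apply Lemma \ref{horizontal} to $z$ and to $1/z$.
This gives $\Lambda_{j}\otimes\Q$ by linear algebra.
Let $P\in\Z[T]$ be monic, squarefree modulo $p$, and of degree $jr^{2}+1$.
We claim that $h\in\Lambda_{j}\otimes\Q$ lies in $\Lambda_{j}$ if and only if its values at all points of the fiber $P(z)=0$ are integral at all primes above $p$.
Necessity is clear.
Suppose that $\mu=\min_{v}v(h)<0$, and that the minimum is attained at a component $v$ of multiplicity $m\leq r$.
Then $h^{m}/p^{m\mu}$ is a section of $O(jm)$ which has at most $jr^{2}$ geometric zeros on $v$.
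So it is a unit at some closed point where $P(z)$ vanishes.
Since $A/P(z)A$ is finite flat over $\Z_{(p)}$, this closed point is the specialization of a point of the fiber, and $h$ is not integral there.
This proves the claim.
Thus $\Lambda_{j}$ is the preimage of the $p$-maximal order of $(A\otimes\Q/(P(z)))_{\red}$, and we can compute it by \ref{standard}.
Taking $j=j_{0}$ proves assertion 1.
For assertion 4, use the same fiber, with $P$ a lift of the minimal polynomial of $z$ modulo $\fm$.

Next, we prove assertion 2 on the chart $\Spec A$; the other chart is treated in the same way.
By the decomposition of $\cE_{k}$, the relations among the generators $\Lambda_{j_{0}}/p\Lambda_{j_{0}}$ of $A/pA$ are generated by those of degree at most $1$ in $z$.
So we can compute a $k[z]$-basis of $A/pA$.
Any lift of it is a $(\Z/p^{2})[z]$-basis of $A/p^{2}A$.
We have $\Lambda_{j}\cap p^{t}A=p^{t}\Lambda_{j}$, so the multiplication table is found by linear algebra in $\Lambda_{j}/p^{2}\Lambda_{j}$, with $j$ polynomially bounded.
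By \ref{standard}, we obtain the radical $I$ of $pA$, the components, their multiplicities, and the normalization of $A/I$.
By Nakayama's lemma, a closed point is good if and only if $A/I$ is normal there and $I/I^{2}$ is torsion-free there.
The bad points therefore form the union of the supports of two modules of finite length: the normalization of $A/I$ modulo $A/I$, and the torsion submodule of $I/I^{2}$.
Since $p^{2}A\subset I^{2}$, we can compute both by linear algebra over $k[z]$.

For assertion 3, use the characteristic polynomial of $g$ to write $g=a/(p^{t}b)$, with $a\in A$, $t\geq 0$, and $b\in\Z[z]\setminus p\Z[z]$.
Choose $\varepsilon\in A$ which vanishes on every component except $v$ and does not vanish on $v$.
Then $v(g)\geq 0$ if and only if $\varepsilon^{rt}a\in p^{t}A$.
In this case, the residue of $g$ is the quotient of the residues of $\varepsilon^{rt}a/p^{t}$ and $\varepsilon^{rt}b$.
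All these elements lie in $\Lambda_{j}$ for a polynomially bounded $j$.
\end{proof}

\subsection{The next discoid}

\begin{nota-dfn}
A pair $(\varphi,\lambda)$ as in \ref{discoid} is {\em small} if $\deg\varphi\leq N$, the coefficients of $\varphi$ lie in $[0,p^{M+1})$, $\lambda\leq M$, and the denominator of $\lambda$ is at most $N$.
Then $\deg z(\varphi,\lambda)\leq N^{2}$.

A {\em state} is a triple $\sigma=(\varphi,\lambda,\fm)$, where $(\varphi,\lambda)$ is small and $\fm$ is a bad point of the special fiber of $\Spec A_{z(\varphi,\lambda)}$.
We put $w_{\sigma}=w(\varphi,\lambda)$.
We write $U_{\sigma}\subset X_{K}^{\an}$ for the residue class of $\fm$, and $S_{\sigma}=x(U_{\sigma})$.
Thus $S_{\sigma}$ is a connected component of $D(\varphi,\lambda)\setminus\{w_{\sigma}\}$, and $U_{\sigma}$ is a connected component of its preimage.
\end{nota-dfn}

\begin{lem}
\label{next}
Given a state $\sigma$, we can compute either a small pair $(\varphi',\lambda')$ with $D(\varphi',\lambda')\subset S_{\sigma}$, or the answer ``stop", in such a way that the following holds.
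If $v\in V^{\ast}\cap U_{\sigma}$, then the answer is a pair, and $x(v)\in D(\varphi',\lambda')$.
\end{lem}

\begin{proof}
Put $w=w_{\sigma}$ and $z=z(\varphi,\lambda)$.
Proposition \ref{normalize}.4 gives an algebraic number $\alpha\in S_{\sigma}$, specified by a number field and a prime above $p$.
By \ref{discoid}, a nonzero $g\in K[x]$ has a root in $S_{\sigma}$ if and only if $\ord g(\alpha)>w(g)$.

Let $P\in\Z[T]$ be monic of degree $N+1$ and squarefree modulo $p$.
The roots $\beta$ of $P(z(x))$ are centers of $w$.
They lie in at least $N+1$ distinct open discs with the same radius as $w$.
So $w(g)=\min_{\beta}\ord g(\beta)$ whenever $\deg g\leq N$.
For $s\leq N$, and for $\mu\in[0,1)$ with denominator at most $N^{2}$, we can therefore compute the $\Z_{(p)}$-lattices
$$\{g\in\Q[x]_{\leq s}\mid w(g)>\mu\}\ \subset\ \{g\in\Q[x]_{\leq s}\mid w(g)\geq\mu,\ \ord g(\alpha)>\mu\}.$$
They differ for some $\mu$ exactly when some nonzero polynomial in $\Q[x]_{\leq s}$ has a root in $S_{\sigma}$.
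By density, this is equivalent to the same condition over $K$.

If there is no such $s\leq N$, answer ``stop".
Otherwise, we obtain a monic polynomial $\varphi'$ of least degree with a root in $S_{\sigma}$.
It is irreducible over $K$ and has coefficients in $\Z_{(p)}$.
If $w(\varphi')\geq M$, answer ``stop".
Otherwise, reduce its coefficients modulo $p^{M+1}$.
This preserves $w(\varphi')$ and the inequality $\ord\varphi'(\alpha)>w(\varphi')$, and hence irreducibility.
Let $\lambda'$ be the least rational number greater than $w(\varphi')$ with denominator at most $N$.
Then $(\varphi',\lambda')$ is small, and $D(\varphi',\lambda')\subset S_{\sigma}$ by (\ref{openclass}).

Let $v\in V^{\ast}\cap U_{\sigma}$.
By Proposition \ref{radiusbound}, $x(v)$ has a center of degree at most $N$.
This center lies in $S_{\sigma}$, so we do not stop at the first test.
By (\ref{openclass}), (\ref{rootformula}), and the bound on the radius, we have $w(\varphi')<v(\varphi')\leq M$.
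So we do not stop at the second test either.
The denominator of $v(\varphi')$ is at most $m_{v}\leq N$, and hence $v(\varphi')\geq\lambda'$.
\end{proof}

\section{The algorithm}
\label{search}
In this section, we search for the image of $V^{\ast}$ in the line and prove the main results.

\subsection{The search}

\begin{dfn}
\label{searchdef}
Put $J=MN^{4}$.
We construct a forest of states and a set $W$ of points of the line.
Initially $W=\{w_{0}\}$, and the states of depth $0$ are all states of the form $(x,0,\fm)$.
For each state $\sigma$ of depth $j<J$, apply Lemma \ref{next}.
If it returns $(\varphi',\lambda')$, add $w(\varphi',\lambda')$ to $W$, and let the children of $\sigma$ be the states
$$\sigma'=(\varphi',\lambda',\fm')\quad\text{with}\quad U_{\sigma'}\subset U_{\sigma}.$$
\end{dfn}

The class $U_{\sigma'}$ is connected and lies over $S_{\sigma}$.
So the inclusion can be tested on one point: take the point given by Proposition \ref{normalize}.4 for $\fm'$, and evaluate generators of $\fm$ at it.
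Small pairs have polynomially bounded size, and $A_{z(\varphi',\lambda')}$ is computed from $f$ and the pair alone.
Hence the cost of treating one state is polynomially bounded, independently of its depth.

\begin{prop}
\label{complete}
For every $v\in V^{\ast}$ with $v(x)\geq 0$, we have $x(v)\in W$.
\end{prop}

\begin{proof}
Suppose that $x(v)\notin W$.
We construct states $\sigma_{j}$ of depth $j$ with $v\in U_{\sigma_{j}}$, for $0\leq j\leq J$.
Since $v\notin V_{0}$, it lies in a residue class of $\Spec A_{x}$.
This class is bad by Lemma \ref{badclass}, which gives $\sigma_{0}$.
For $\sigma_{j}$ with $j<J$, Lemma \ref{next} returns a discoid containing $x(v)$, and $x(v)$ is not its boundary point.
So $v$ lies in a residue class of the new affine model.
This class is contained in $U_{\sigma_{j}}$, and it is bad by Lemma \ref{badclass}.
This gives $\sigma_{j+1}$.

Let $\alpha$ be a center of $x(v)$ of degree at most $N$, with minimal polynomial $\psi$.
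Then $\alpha$ is a center of each $w_{\sigma_{j}}$, and the radii of these points increase strictly and remain less than $M/N$.
By (\ref{rootformula}), the numbers $w_{\sigma_{j}}(\psi)$ increase strictly and lie in $[0,M)$.
Their denominators are at most $N^{2}$, so consecutive ones differ by at least $N^{-4}$.
This contradicts $J=MN^{4}$.
\end{proof}

\subsection{The size of the search}

\begin{prop}
\label{searchsize}
The number of states of depth $j$ is at most
$$c_{0}+(j+1)\,c_{0}\,n\,(n+c_{0}).$$
\end{prop}

\begin{proof}
By induction, the classes $U_{\sigma}$ of a given depth are pairwise disjoint.
The boundary of $U_{\sigma}$ lies over $w_{\sigma}$, and $U_{\sigma}$ maps beyond $w_{\sigma}$.
Consequently:
\begin{itemize}
\item[($\ast$)]
An ascending path never passes from a boundary point of $U_{\sigma}$ into $U_{\sigma}$.
\end{itemize}
The same holds for the connected components of $U_{\sigma}$ over $\breve{K}$, which we call geometric classes.
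Call $\sigma$ {\em inner} if $U_{\sigma}$ meets $\Gamma$, and {\em outer} otherwise.

First, we show that there are at most $c_{0}$ inner states of each depth.
By Proposition \ref{multbound}, it suffices to show that two disjoint geometric classes $U,U'$ cannot meet the same edge of $\Gamma$.
Suppose that they meet it at $a$ and $a'$.
Let $u$ be the first point outside $U$ on the part of the edge from $a$ to $a'$.
An ascending path from $u$ is injective and ends in $V_{0}$, so it stays in $\Gamma$.
By ($\ast$), it does not start toward $a$.
It therefore follows the edge in the other direction up to a node, and on the way it enters $U'$ from the boundary of $U'$.
This contradicts ($\ast$).

Next, we describe the outer states.
A geometric class $U$ of an outer state lies in a maximal tail $T$.
At a point of $T$, every ascending path starts toward the base of $T$.
By ($\ast$), every direction from a boundary point of $U$ into $U$ thus points away from $\Gamma$.
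Since $T$ is uniquely path connected, $U$ has only one boundary point $u$, and it is a connected component of $X_{\breve{K}}^{\an}\setminus\{u\}$.
Either $U=T$, or $U$ is one of the tails of Lemma \ref{taillemma}.2.
In both cases, it is a nontrivial tail, because its closed point is bad.
Descending to $K$, we obtain the following:
\begin{itemize}
\item
The class of an outer state has a single boundary point $u$, and $\deg U_{\sigma}\leq n_{u}$.
For the inequality, let $t\in S_{\sigma}$ tend to $w_{\sigma}$; then the points of $U_{\sigma}$ above $t$ tend to $u$.
\item
A point $u\notin\Gamma$ is the boundary point of at most one such class, by Lemma \ref{taillemma}.2.
\item
At most $c_{0}$ such classes have their boundary point in $\Gamma$, by Proposition \ref{multbound}.
\end{itemize}

Let $s_{j}$ be the sum of $\deg U_{\sigma}$ over the outer states of depth $j$.
Since $V_{0}\subset\Gamma$, we have $s_{0}\leq c_{0}n$.
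Let $\sigma$ be a state with children, and let $w'\in S_{\sigma}$ be the point which it adds to $W$.
The boundary points of the classes of its children are points of $U_{\sigma}$ above $w'$.
If $\sigma$ is outer, these points lie outside $\Gamma$, so
$$\sum_{\sigma'\text{ child of }\sigma}\deg U_{\sigma'}\ \leq\sum_{u\in U_{\sigma},\ x(u)=w'}n_{u}\ =\ \deg U_{\sigma}.$$
If $\sigma$ is inner, it has at most $n+c_{0}$ outer children, each of degree at most $n$.
Hence $s_{j+1}\leq s_{j}+c_{0}n(n+c_{0})$.
The number of outer states of depth $j$ is at most $s_{j}$, and the proposition follows.
\end{proof}

\subsection{Proofs of the main results}

\begin{thm}
\label{overQ}
Given $f$ and $p$ as in \ref{setting}, we can compute a function $z\in\Q(x)$ with $V^{\ast}\subset V(\cY_{z})$, the data of Proposition \ref{normalize} for $\cY_{z}$, the subset $V^{\ast}$, and the geometric dual graph of $\cX^{\ast}$ with its multiplicities, genera, and Frobenius action.
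\end{thm}

\begin{proof}
Run the search of Definition \ref{searchdef}.
Run it again for the coordinate $1/x$, starting only from the states over $1/x=0$.
By Proposition \ref{searchsize}, this takes polynomial time.
By Proposition \ref{complete} and its proof, the union $W$ of the two resulting sets contains $x(V^{\ast})$.
The two sets share only $w_{0}$.
We remove repetitions within each set as follows: two small pairs define the same point if and only if each boundary point lies in the other discoid, and this can be tested by the formula for $w(g)$ in the proof of Lemma \ref{next}.

For each $w\in W$, we now have a function $z_{w}\in\Q(x)$ of degree at most $N^{2}$ which has transcendental residue at $w$ and at no other point.
Choose a monic $P\in\Z[T]$ of degree $N^{2}+1$ which is irreducible modulo $p$, and put
$$z=\sum_{w\in W}\frac{1}{P(z_{w})}.$$
Let $w'\neq w$ be points of $W$.
Either $w'(z_{w})<0$, or the residue of $z_{w}$ at $w'$ is algebraic over $k$ of degree at most $N^{2}$.
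In both cases, $1/P(z_{w})$ is integral at $w'$ with algebraic residue.
Thus $z$ has transcendental residue at every point of $W$, and $V(\cY_{z})\supset x^{-1}(W)\supset V^{\ast}$.
The size of $z$ is polynomially bounded.

Apply Proposition \ref{normalize} to $z$.
A component lies in $V_{0}$ exactly when $x$ is integral there with nonconstant residue, so we can identify $V_{0}$.
The constant fields of the components, and the residue fields of the bad points and their branches, have polynomially bounded degrees.
For each prime $\ell$ up to this bound, fix a tower of extensions of $k$ of $\ell$-power degree.
Tensor products of these give compatible models of all the finite fields needed, without forming their compositum.
Listing the embeddings into these models gives the graph $G(\cY_{z})$ over $\overline{k}$ with its Frobenius action.
We conclude by Proposition \ref{recover}.
\end{proof}

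\begin{proof}[Proof of Theorem \ref{main}]
Regard $L(C)$ as a finite extension of $\Q(x)$.
By choosing a primitive element and clearing denominators, we can compute a presentation of it as in \ref{setting}.
Then $X$ is the disjoint union of the base changes of $C$ to the completions of $L$ above $p$.
A normal model of $X$ is a disjoint union of normal models of these curves.

Apply Theorem \ref{overQ}.
By Proposition \ref{normalize}.3, applied to generators of $\fp$ and of the $p$-maximal order of $L$, we can select the part of the geometric special fiber which belongs to $\fp$ and to one embedding of its residue field.
We divide the multiplicities by the ramification index of $\fp$, and replace Frobenius by its power given by the residue degree of $\fp$.
The self-intersection numbers are determined by the fact that the special fiber has intersection number $0$ with each component.
This gives all the data for $\cY$ and $\cX^{\ast}$.

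The model $\cC_{\min}$ is obtained by successively contracting components of arithmetic genus $0$ and self-intersection $-1$.
Its formation commutes with unramified base change, so we may contract geometric components.
The contraction of $E$ preserves the other multiplicities.
It adds $(E'\cdot E)(E''\cdot E)$ to $E'\cdot E''$, and $\binom{E'\cdot E}{2}$ to the arithmetic genus of $E'$.
The numbers $-E'^{2}$ do not increase, and
$$\sum_{E''\neq E'}m_{E''}(E'\cdot E'')=-m_{E'}E'^{2}.$$
So all these numbers remain polynomially bounded.
This gives the data for $\cC_{\min}$.
The deterministic bound follows from \ref{standard}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{tamagawa}]
Let $\mathcal{I}$ be the set of geometric components of the special fiber of $\cX^{\ast}$.
Let $\alpha:\Z^{\mathcal{I}}\to\Z^{\mathcal{I}}$ be the intersection matrix, and $\beta:\Z^{\mathcal{I}}\to\Z$ the map given by the multiplicities.
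By Raynaud's theorem \cite[Section 9.6, Theorem 1]{BLR}, the geometric component group is $\operatorname{Ker}\beta/\operatorname{Im}\alpha$.
This isomorphism is Galois equivariant by \cite[Theorem 1.1]{BL}.
The Tamagawa number is the order of the subgroup fixed by Frobenius.
Both are obtained from the output of Theorem \ref{main} by linear algebra over $\Z$.
\end{proof}

\begin{thebibliography}{DDMM}

\bibitem[APZ]{APZ} V. Alexandru, N. Popescu, and A. Zaharescu, A theorem of characterization of residual transcendental extensions of a valuation, J. Math. Kyoto Univ. 28 (1988).

\bibitem[AW]{AW} M. Artin and G. Winters, Degenerate fibres and stable reduction of curves, Topology 10 (1971).

\bibitem[BN]{BN} M. Baker and J. Nicaise, Weight functions on Berkovich curves, Algebra Number Theory 10 (2016).

\bibitem[Be]{Be} E. R. Berlekamp, Factoring polynomials over large finite fields, Math. Comp. 24 (1970).

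\bibitem[BL]{BL} S. Bosch and Q. Liu, Rational points of the group of components of a N\'eron model, Manuscripta Math. 98 (1999).

\bibitem[BLR]{BLR} S. Bosch, W. L\"utkebohmert, and M. Raynaud, {\em N\'eron Models}, Springer, 1990.

\bibitem[BuL]{BuL} J. A. Buchmann and H. W. Lenstra, Jr., Approximating rings of integers of number fields, J. Th\'eor. Nombres Bordeaux 6 (1994).

\bibitem[Ch1]{Ch1} A. L. Chistov, Polynomial complexity of the Newton--Puiseux algorithm, Lecture Notes in Comput. Sci. 233, Springer, 1986.

\bibitem[Ch2]{Ch2} A. L. Chistov, The complexity of constructing the ring of integers of a global field, Soviet Math. Dokl. 39 (1989).

\bibitem[Do]{Do} T. Dokchitser, Models of curves over discrete valuation rings, Duke Math. J. 170 (2021).

\bibitem[DDMM]{DDMM} T. Dokchitser, V. Dokchitser, C. Maistret, and A. Morgan, Arithmetic of hyperelliptic curves over local fields, Math. Ann. 385 (2023).

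\bibitem[Du]{Du} A. Ducros, {\em La structure des courbes analytiques}, book manuscript.

\bibitem[FT]{FT} L. Fantini and D. Turchetti, Triangulations of non-archimedean curves, semi-stable reduction, and ramification, Ann. Inst. Fourier 73 (2023).

\bibitem[FN]{FN} O. Faraggi and S. Nowell, Models of hyperelliptic curves with tame potentially semistable reduction, Trans. London Math. Soc. 7 (2020).

\bibitem[He]{He} F. Hess, Computing Riemann--Roch spaces in algebraic function fields and related topics, J. Symbolic Comput. 33 (2002).

\bibitem[IRS]{IRS} G. Ivanyos, L. R\'onyai, and \'A. Sz\'ant\'o, Decomposition of algebras over $\F_{q}(X_{1},\ldots,X_{m})$, Appl. Algebra Engrg. Comm. Comput. 5 (1994).

\bibitem[Ka]{Ka} R. Kannan, Solving systems of linear equations over polynomials, Theoret. Comput. Sci. 39 (1985).

\bibitem[KB]{KB} R. Kannan and A. Bachem, Polynomial algorithms for computing the Smith and Hermite normal forms of an integer matrix, SIAM J. Comput. 8 (1979).

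\bibitem[LLL]{LLL} A. K. Lenstra, H. W. Lenstra, Jr., and L. Lov\'asz, Factoring polynomials with rational coefficients, Math. Ann. 261 (1982).

\bibitem[Le]{Le} H. W. Lenstra, Jr., Algorithms in algebraic number theory, Bull. Amer. Math. Soc. 26 (1992).

\bibitem[Lip]{Lip} J. Lipman, Desingularization of two-dimensional schemes, Ann. of Math. 107 (1978).

\bibitem[Liu]{Liu} Q. Liu, {\em Algebraic Geometry and Arithmetic Curves}, Oxford University Press, 2002.

\bibitem[Liu2]{Liu2} Q. Liu, Mod\`eles minimaux des courbes de genre deux, J. Reine Angew. Math. 453 (1994).

\bibitem[Liu3]{Liu3} Q. Liu, Minimal Weierstrass models and regular models of hyperelliptic curves, arXiv:2603.19065.

\bibitem[Mac]{Mac} S. MacLane, A construction for absolute values in polynomial rings, Trans. Amer. Math. Soc. 40 (1936).

\bibitem[Mu]{Mu} S. Muselli, Regular models of hyperelliptic curves, Indag. Math. 35 (2024).

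\bibitem[OW]{OW} A. Obus and S. Wewers, Explicit resolution of weak wild quotient singularities on arithmetic surfaces, J. Algebraic Geom. 29 (2020).

\bibitem[Ru]{Ru} J. R\"uth, {\em Models of Curves and Valuations}, Ph.D. thesis, Universit\"at Ulm, 2014.

\bibitem[Sh]{Sh} V. Shoup, New algorithms for finding irreducible polynomials over finite fields, Math. Comp. 54 (1990).

\bibitem[Ta]{Ta} J. Tate, Algorithm for determining the type of a singular fiber in an elliptic pencil, Lecture Notes in Math. 476, Springer, 1975.

\end{thebibliography}

\end{document}
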